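# Bott's generating varieties and the integral motive of the stack of G-bundles on a curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Voevodsky motive of the stack of $G$-bundles on a curve for every split reductive group with simply connected derived group. Only the exponential characteristic and the torsion primes of $G$ are inverted, and we show that the torsion primes must be inverted. For $GL_n$ this proves a conjecture of Hoskins and Pepin Lehalleur, previously known with rational coefficients. We also obtain the Behrend–Dhillon formula for all types in the completed Grothendieck ring of motives. The proof carries Anderson's equivariant form of Bott's generating-variety method over to families of points on the curve.

## 1. Introduction

Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over a field $k$ of exponential characteristic $p$. Let $DM(k,\Lambda)$ be Voevodsky's category of Nisnevich motives, and write $M\{n\}=M(n)[2n]$.

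Let $G$ be split, semisimple and simply connected, with exponents $e_1,\dots,e_r$. For $m\in\mathbb N^r$ put $C^{(m)}=\prod_i\operatorname{Sym}^{m_i}C$ and $m\cdot e=\sum m_ie_i$. Define
$$Z(C,\Lambda\{a\})=\bigoplus_{j\ge0}M(\operatorname{Sym}^jC)\{aj\},\qquad
\mathcal Z_G=\bigotimes_{i=1}^rZ(C,\Lambda\{e_i\})=\bigoplus_mM(C^{(m)})\{m\cdot e\}.$$
The *torsion primes* of $G$ are those of its simple factors:

| Type | $A_n,\ C_n$ | $B_n\ (n\ge3),\ D_n\ (n\ge4),\ G_2$ | $F_4,\ E_6,\ E_7$ | $E_8$ |
|---|---|---|---|---|
| Primes | none | 2 | 2, 3 | 2, 3, 5 |

### Previous results

The point count of $\mathrm{Bun}_G$ is due to Harder [Ha]. Its rational and $\ell$-adic cohomology were computed by Atiyah–Bott [AB], Heinloth–Schmitt [HS] and Gaitsgory–Lurie [GL]. Two conjectures lift these formulas to motives.

* Behrend and Dhillon [BD, §3] conjectured a formula for the class of the stack of bundles under any split semisimple group. It is stated in a completed Grothendieck ring of varieties modulo torsor relations. They proved it for $SL_n$ and for $C=\mathbb P^1$.
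* Hoskins and Pepin Lehalleur [HP1, Conjecture 1.3] conjectured a formula for the motive of the stack of vector bundles, with general coefficients. They proved it with rational coefficients in [HP2].

For vector bundles on $\mathbb P^1$, the integral Chow ring was computed by Larson [La]. In positive genus I know of no earlier determination of the integral motive in rank greater than one, or of the rational motive outside type $A$.

### New results

**Theorem A.** *Let $\Lambda$ be a commutative ring in which $p$ and the torsion primes of $G$ are invertible.*

1. *$M(\mathrm{Bun}_G)\simeq\mathcal Z_G$ in $DM(k,\Lambda)$.*
2. *Let $G'$ be split reductive with derived group $G$, and let $A=G'/G$. For every degree $\theta\in X_*(A)$,*
$$M(\mathrm{Bun}^\theta_{G'})\simeq M(\mathrm{Bun}_A^\theta)\otimes\mathcal Z_G .$$

*Conversely, for $k=\mathbb C$, statement (1) fails for every $\Lambda$ in which some torsion prime of $G$ is not invertible.*

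No rational point on $C$ is needed. In characteristic zero the theorem holds over $\mathbb Z$ for $GL_n$, $SL_n$ and $Sp_{2n}$.

**Corollary B** (the Hoskins–Pepin Lehalleur conjecture). *If $C(k)\neq\emptyset$ and $p$ is invertible in $\Lambda$, then*
$$M(\mathrm{Bun}_{n,d})\simeq M(\operatorname{Jac}C)\otimes M(B\mathbb G_m)\otimes\bigotimes_{i=1}^{n-1}Z(C,\Lambda\{i\}).$$

**Theorem C.** *Suppose $C(k)\ne\emptyset$. Let $\bar G$ be any split semisimple group, with simply connected cover $G$. Then $M(\mathrm{Bun}^\theta_{\bar G})\simeq\mathcal Z_G$ in $DM(k,\mathbb Q)$ for every $\theta\in\pi_1(\bar G)$.*

Filter $K_0(DM_{gm}(k,\Lambda))$ by the classes of objects in the thick subcategories generated by the $M^c(X)\{-a\}$ with $\dim X-a\le-n$. Let $\widehat K_0(\Lambda)$ be the completion. The map $X\mapsto[M^c(X)]$ sends the class of a stack, as defined in [BD], to this ring.

**Corollary D.** *For $\Lambda$ as in Theorem A, we have in $\widehat K_0(\Lambda)$*
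$$[\mathrm{Bun}_G]=\mathbb L^{(g-1)\dim G}\prod_{i=1}^r\ \sum_{j\ge0}[\operatorname{Sym}^jC]\,\mathbb L^{-j(e_i+1)}.$$
*In the situation of Theorem C, $[\mathrm{Bun}_{\bar G}]$ is $|\pi_1(\bar G)|$ times this element of $\widehat K_0(\mathbb Q)$.*

This is the image in motives of the Behrend–Dhillon conjecture. We do not prove their conjecture in the Grothendieck ring of varieties itself.

### Method

Bott [Bo] showed that the homology of the affine Grassmannian is generated, under the Pontryagin product, by cycles on a *generating variety*. For $SL_n$ this variety is $\mathbb P^{n-1}$. Anderson [An, §4] observed that the method works integrally with parameters. One defines a map using all symmetrized powers of the generating variety over the parameter space. Graded Nakayama then reduces its invertibility to Bott's theorem.

Anderson's parameter space is the classifying space of a torus. Ours are families of finite subsets of $C$. Section 4 constructs the symmetrized cycles over $C^{(m)}$ without dividing by factorials. Section 5 gives the Nakayama argument, with Chow classes of positive codimension in place of the equivariant parameters.

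The passage from affine Grassmannians to $\mathrm{Bun}_G$ in §3 follows Drinfeld–Simpson [DS] and the contractibility of spaces of rational maps [Ga, GL]. A motivic form of contractibility is the subject of [El]. Since integral motives do not satisfy étale descent, we must also control the degrees of the extensions that trivialize a bundle.

## 2. Motives of presheaves

We may assume that $k$ is perfect [CD1, Proposition 8.1]. Unless stated otherwise, schemes are separated and of finite type over $k$. By extension of coefficients, it suffices to prove Theorem A(1) and (2) for $\Lambda=\mathbb Z[1/pt]$, where $t$ is the product of the torsion primes. We fix this ring through §5. Cycles and Chow groups have coefficients in $\Lambda$.

### 2.1. Standard facts

Let $DM(S)$ be the stable $\infty$-category of cdh-motives over $S$. It has the six operations and localization [CD1]. Finite universal homeomorphisms induce equivalences [EK]. The pullbacks to the points of $S$ are jointly conservative [CD2, §4.3].

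Let $\omega_S$ be the $!$-pullback of $\Lambda$ from $k$. For $f:X\to S$ put $M_S(X)=f_!\omega_X$. Then $M=M_k$ is Voevodsky's motive, and $M(X)$ is the $!$-pushforward of $M_S(X)$.

* If $f$ is smooth, then $M_S(X)=\Lambda_S(X)\otimes\omega_S$, where $\Lambda_S(X)=f_\sharp\Lambda$ commutes with pullback.
* If $f$ is proper and $h:S'\to S$ is arbitrary, then $h^!M_S(X)=M_{S'}(X\times_SS')$.

Extend $M_S$ by colimits to presheaves of spaces on $S$-schemes. The second property extends to ind-proper ind-schemes, since $h^!$ preserves colimits. This also defines the motive of a stack. Section 6 shows that it agrees with the definition by approximation in [HP1].

We have $\operatorname{Hom}(\Lambda_Y\{j\},\omega_Y)=CH_j(Y)$ by [CD1, §8]. Suppose $N$ is smooth and equidimensional and $Y\to N$ is proper. A class $z\in CH_{\dim N+n}(Y)$ is then a morphism $\omega_N\{n\}\to M_N(Y)$. Applying $f_!f^!$ for schemes $f:X\to N$ and taking colimits gives a map
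$$z_{\mathcal X}:M(\mathcal X)\{n\}\longrightarrow M(\mathcal X\times_NY),\tag{1}$$
natural in the presheaf $\mathcal X$ over $N$. For $X$ smooth, the morphism $f^!z$ is given by Fulton's refined Gysin pullback of $z$ [Ji]. We use this comparison only in torsion-free Chow groups, so the rational statement in [Ji] suffices.

### 2.2. Universal equivalences

Call $\mathcal X\to\mathcal Y$ a *universal equivalence* if $M(\mathcal X\times_{\mathcal Y}S)\to M(S)$ is invertible for every scheme $S\to\mathcal Y$. Taking colimits, the same then holds with $S$ replaced by any presheaf over $\mathcal Y$.

A *$\Lambda$-cover* is a family of smooth maps $S_a\to S$ with the following property: for every $s\in S$, the degrees over $\kappa(s)$ of the closed points of the fibres $(S_a)_s$ generate the unit ideal of $\Lambda$. Such covers are stable under base change and include Zariski covers.

**Lemma 2.1.**

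(a) *Suppose every scheme $S\to\mathcal Y$ has a $\Lambda$-cover such that each $\mathcal X\times_{\mathcal Y}S_a\to S_a$ is a universal equivalence. Then $\mathcal X\to\mathcal Y$ is a universal equivalence.*

(b) *Let $V_1\to V_2\to\cdots$ be vector bundles over $S$, with open subsets $U_j\subset V_j$ preserved by the transition maps. Suppose $V_j\setminus U_j$ has codimension at least $c_j$ in every fibre, where $c_j\to\infty$. Then $\operatorname{colim}U_j\to S$ is a universal equivalence.*

*Proof.* (a) Let $S_\bullet$ be the Čech nerve of a $\Lambda$-cover, and let $F$ be the cone of $\operatorname{colim}\Lambda_S(S_\bullet)\to\Lambda_S$. The pullback of $F$ to each $S_a$ vanishes, because the cover acquires a section there. By transfer, the identity of $F|_s$ is killed by the degree of every closed point of $(S_a)_s$. Hence $F=0$, and $\operatorname{colim}M(S_\bullet)=M(S)$.

By base change and colimits, $\operatorname{colim}M(\mathcal X'\times_SS_\bullet)=M(\mathcal X')$ for every presheaf $\mathcal X'$ over $S$. Take $\mathcal X'=\mathcal X\times_{\mathcal Y}S$ and compare the two nerves term by term.

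(b) The hypotheses are stable under base change, so it suffices to show that $\operatorname{colim}\Lambda_S(U_j)\to\Lambda_S$ is invertible. This can be checked at points. Over a field, [HP1, Proposition 2.13] says that removing closed subsets of codimension tending to infinity from a sequence of smooth schemes does not change the colimit of their motives. Conclude by homotopy invariance. ∎

By (a), if a subpresheaf contains every section Zariski-locally, its inclusion is a universal equivalence.

### 2.3. Supports

A *divisor* on $C_S=C\times S$ will mean a relative effective Cartier divisor. Fix a scheme $\Sigma$. Let $\mathcal R$ be the category of pairs $(S,D)$, where $S$ is a $\Sigma$-scheme and $D$ is a divisor meeting every fibre of $C_S\to S$. A morphism $(S,D)\to(S_1,D_1)$ is a $\Sigma$-map $f$ with $|D|\subset|f^*D_1|$.

Let $\mathcal X$ be a presheaf of sets on $\Sigma$-schemes. A *support structure* on $\mathcal X$ is a relation "$x\in\mathcal X(S)$ is supported on $D$" such that:

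* it is preserved by pullback and by enlarging $|D|$;
* every $x$ is, Zariski-locally on $S$, supported on some $D$.

For $(S,D)\in\mathcal R$ put
$$\mathcal X_D(S')=\{(h:S'\to S,\ x\in\mathcal X(S')):x\text{ is supported on }h^*D\}.$$

**Lemma 2.2.** *The map $\operatorname{colim}_{\mathcal R}M(\mathcal X_D)\to M(\mathcal X)$ is invertible.*

*Proof.* The fibre of $\operatorname{colim}_{\mathcal R}\mathcal X_D(S')$ over $x\in\mathcal X(S')$ is the nerve of the category of triples $(S,D,h)$ with $x$ supported on $h^*D$. The natural morphism $(S',h^*D,\mathrm{id})\to(S,D,h)$ retracts this nerve onto that of the preordered set of divisors on $C_{S'}$ that meet every fibre and support $x$. This set is closed under addition, so its nerve is empty or contractible. Thus $\operatorname{colim}\mathcal X_D$ is a subpresheaf of $\mathcal X$ containing every section Zariski-locally. ∎

## 3. Bundles with a rational trivialization

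Fix a split maximal torus and a Borel subgroup $T\subset B\subset G$, and let $W$ be the Weyl group. Let $\Sigma$ be smooth, equidimensional and quasi-projective. Let $L$ be a torsor on $C_\Sigma$ under the adjoint torus $T_{\rm ad}$. Twisting by $L$ gives group schemes $\mathcal B\subset\mathcal G$ on $C_\Sigma$. Let $\mathrm{Bun}_{\mathcal G}\to\Sigma$ be the stack of $\mathcal G$-torsors. For Theorem A(1), take $\Sigma=\operatorname{Spec}k$ and $L$ trivial.

A *domain* in $C_S$ is an open subset meeting every fibre. Domains are schematically dense. Locally on $S$, a domain contains the complement of a divisor. Indeed, take a section of a high power of an ample bundle that vanishes off the domain but not identically on a given fibre.

Let $\mathrm{Gr}^{\rm rat}(S)$ classify $\mathcal G$-torsors on $C_S$ trivialized on a domain, up to shrinking the domain. These objects have no nontrivial automorphisms, so $\mathrm{Gr}^{\rm rat}$ is a presheaf of sets.

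Say that a point is supported on $D$ if its trivialization extends to $C_S\setminus D$. Then $\mathrm{Gr}_D:=(\mathrm{Gr}^{\rm rat})_D$ is the Beilinson–Drinfeld Grassmannian. It is ind-projective over $S$, depends only on the formal neighbourhood of $D$, and factorizes over disjoint unions of divisors [Zh, §3.1].

**Proposition 3.1.** *The map $\mathrm{Gr}^{\rm rat}\to\mathrm{Bun}_{\mathcal G}$ is a universal equivalence.*

We need two lemmas. Let $\mathrm{Rat}(Y)(S)$ be the set of maps from a domain in $C_S$ to $Y$, up to shrinking.

**Lemma 3.2.** *The map $\mathrm{Rat}(G)\to\operatorname{Spec}k$ is a universal equivalence.*

*Proof.* First let $Y\subset\mathbb A^d$ be a nonempty open subset. Say that a rational map to $Y$ is supported on $D$ if it extends to a morphism $C_S\setminus D\to\mathbb A^d$. Then $\mathrm{Rat}(Y)_D=\operatorname{colim}U_j$. Here, for large $j$, $U_j$ is the open subset of the vector bundle with fibres $H^0(C_s,\mathcal O(jD))^d$ consisting of maps that land generically in $Y$.

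In a geometric fibre, evaluation at $c$ distinct points outside $D$ is surjective when $j-c>2g-2$. It sends the complement of $U_j$ into $(\mathbb A^d\setminus Y)^c$. That complement therefore has codimension at least $c$, and Lemma 2.1(b) gives $M(\mathrm{Rat}(Y)_D)=M(S)$.

Now apply Lemma 2.2 over an arbitrary base $S_0$, both to $S_0\times\mathrm{Rat}(Y)$ and to $S_0$ with every section supported on every divisor. We get $M(S_0\times\mathrm{Rat}(Y))=M(S_0)$.

The translates $Y_w$ of the big cell, $w\in W$, cover $G$. All their finite intersections are isomorphic to nonempty open subsets of $\mathbb A^{\dim G}$. The subpresheaves $\mathrm{Rat}(Y_w)$ cover $\mathrm{Rat}(G)$ Zariski-locally, and $\mathrm{Rat}$ preserves intersections. Thus $M(S_0\times\mathrm{Rat}(G))$ is the colimit of the constant diagram $M(S_0)$ over the contractible poset of nonempty subsets of $W$. ∎

The next lemma is a variant of Serre's refinement of Steinberg's theorem [Se, §4].

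**Lemma 3.3.** *Let $\ell$ be a prime not dividing $pt$. Let $K\supset k$ be a perfect field whose absolute Galois group is pro-$\ell$. Then every $G$-torsor over $F=K(C)$ is trivial.*

*Proof.* We may assume $G$ is almost simple. The groups $SL_n$ and $Sp_{2n}$ have no nontrivial torsors over fields.

A $G_2$-torsor is an octonion algebra. Its norm form is isotropic over $\bar K(C)$ by Tsen's theorem, hence over an extension of $F$ of odd degree. By Springer's theorem it is isotropic over $F$, so the algebra is split.

In the remaining cases we use Steinberg's theorem that every class in $H^1(F,G)$ comes from $H^1(F,T')$ for some maximal $F$-torus $T'\subset G$ ([St, §11]; see [BS, §8.6] for imperfect fields). We show that $H^1(F,T')=0$. Since $H^1(\bar K(C),T')=0$, this group is $\ell$-primary.

The Galois group acts on $X_*(T')$, identified with the coroot lattice, through $W$. An $\ell$-Sylow subgroup of $W$ permutes a basis of a sublattice of index prime to $\ell$:

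| Type | Sublattice | Index | Subgroup containing an $\ell$-Sylow |
|---|---|---|---|
| $B_n,D_n$ | $2\mathbb Z^n$ | $2^{n-1}$ | $\mathfrak S_n$ |
| $F_4$ | the whole lattice | 1 | trivial |
| $E_6$ | $A_5\oplus A_1$ | 2 | $\mathfrak S_5$ |
| $E_7$ | $A_7$ | 2 | $\mathfrak S_7$ |
| $E_8$ | $A_8$ | 3 | $\mathfrak S_8$ |

Here $\mathfrak S_j$ permutes the basis $\varepsilon_i-\varepsilon_{j+1}$ of $A_j$. In the last four rows, $|W|$ is $2^73^2$, $2^73^4\cdot5$, $2^{10}3^4\cdot5\cdot7$ and $2^{14}3^55^2\cdot7$.

So over some extension $F'/F$ of degree prime to $\ell$, multiplication on $T'$ by an integer prime to $\ell$ factors through a quasi-trivial torus. By Hilbert 90 that integer kills $H^1(F',T')$. Restriction and corestriction give $H^1(F,T')=0$. ∎

*Proof of Proposition 3.1.* Let $P$ be a $\mathcal G$-torsor on $C_S$. The fibre over $P$ is the presheaf of rational sections of $P$. If $L$ and $P$ are trivial on a domain, this is $S\times\mathrm{Rat}(G)$. By Lemmas 3.2 and 2.1(a), it suffices to achieve this triviality on a $\Lambda$-cover.

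Let $\mathcal S\to S$ parametrize sections $\sigma$ of $P/\mathcal B$ with $H^1(C,\sigma^*\Theta)=0$, where $\Theta$ is the vertical tangent bundle. This is a smooth $S$-scheme, locally of finite type. Over $\mathcal S$ the torsor reduces to $\mathcal B$. Torsors under $T_{\rm ad}$ and $B$ are Zariski-locally trivial. Hence $\mathcal S$ is covered by affine opens $S_a$ over which $L$ and $P$ are trivial on a domain.

We claim that these form a $\Lambda$-cover of $S$. Fix $s\in S$ and a prime $\ell\nmid pt$. Let $K$ be the fixed field of a pro-$\ell$ Sylow subgroup of the absolute Galois group of the perfect closure of $\kappa(s)$. All finite subextensions of $K/\kappa(s)$ have degree prime to $\ell$. It therefore suffices to find a $K$-point of $\mathcal S_s$.

By Lemma 3.3, the generic fibre of $P/\mathcal B\to C_K$ is $(G/B)_{K(C)}$. By properness, sections $\sigma$ correspond to maps $\varphi:C_K\to G/B$. The bundle $\Theta$ has a filtration with line bundle quotients $\Theta_\alpha$, indexed by the positive roots. On the generic fibre these agree with the corresponding bundles $\Theta^0_\alpha$ on $G/B$. On the closure of the graph of the generic identification, $\Theta_\alpha$ and $\Theta^0_\alpha$ differ by a vertical Cartier divisor. Consequently
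$$|\deg\sigma^*\Theta_\alpha-\deg\varphi^*\Theta^0_\alpha|$$
is bounded independently of $\varphi$.

The field $K$ is infinite. The orbit map of a general $K$-point of $G/B$ under the cocharacter $2\rho^\vee$ extends to $u:\mathbb P^1\to G/B$, with $\deg u^*\Theta_\alpha^0=\langle\alpha,4\rho^\vee\rangle>0$. Let $\varphi$ be the composite of $u$ with a map $C_K\to\mathbb P^1$ of large degree. Then every $\sigma^*\Theta_\alpha$ has degree greater than $2g-2$, so $H^1(\sigma^*\Theta)=0$. ∎

## 4. Bott cycles over symmetric powers

Let $\mathrm{Gr}$ be the affine Grassmannian of $G$. Over any field, $CH_*(\mathrm{Gr})$ is free on the Schubert classes. We use these classes to identify it with $H_{2*}(\mathrm{Gr}(\mathbb C);\Lambda)$. The homotopy equivalences
$$\mathrm{Gr}(\mathbb C)\simeq\Omega^2BG(\mathbb C)\simeq\Omega G_c,$$
where $G_c$ is the compact form, make it a commutative ring under the Pontryagin product.

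**Theorem 4.1** (Bott, Borel). *There are classes $v_i\in CH_{e_i}(\mathrm{Gr})$ such that $CH_*(\mathrm{Gr})$ is the polynomial ring $\Lambda[v_1,\dots,v_r]$.*

We recall how this form follows from [Bo, Bor]. The homology of $\Omega G_c$ is free and concentrated in even degrees. If $\mathbb F$ is a field whose characteristic is not a torsion prime, then $H^*(G_c;\mathbb F)$ is exterior on generators of degrees $2e_i+1$. By the path fibration, $H_*(\Omega G_c;\mathbb F)$ is polynomial on generators of degrees $2e_i$. The indecomposables over $\Lambda$ therefore have the same dimension at every prime in each degree, so they form a free module. Lifts of a homogeneous basis generate the ring, and comparing ranks shows that they are algebraically independent.

Fix the $v_i$, written as linear combinations of Schubert varieties. The union of these varieties is a generating variety. For $SL_n$ one can take $v_i=[\mathbb P^i]$ in the variety $\mathbb P^{n-1}\subset\mathrm{Gr}$ used in [An].

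### The cycles

For $m\in\mathbb N^r$ put $N_m=\Sigma\times C^{(m)}$ and $n=\sum m_i$. Let $\mathrm{Gr}_m\to N_m$ be the Beilinson–Drinfeld Grassmannian of the universal divisor $D_1+\dots+D_r$. Let
$$\pi:\Sigma\times C^n\to N_m$$
be the finite flat quotient by $\prod\mathfrak S_{m_i}$.

Over the locus of distinct points, $\pi^*\mathrm{Gr}_m$ is a product of $n$ locally trivial bundles with fibre $\mathrm{Gr}$. Their transition maps come from changing the local coordinate and the trivialization of $L$. Both operations preserve every Schubert variety. So the fibrewise cycle
$$v_1^{\times m_1}\times\dots\times v_r^{\times m_r}$$
is defined over this locus.

This cycle is invariant under $\prod\mathfrak S_{m_i}$, which acts freely there. It is therefore the pullback of a unique cycle over the locus of reduced divisors, as in the transfer of Fulton–MacPherson [FM]. Let $z_m$ be the closure of that cycle in $\mathrm{Gr}_m$, and let $Y_m$ be its support. Then $Y_m\to N_m$ is projective and
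$$z_m\in CH_{\dim N_m+m\cdot e}(Y_m).$$
For $m=0$ we have $Y_0=N_0=\Sigma$.

Locally on $N_m$, the torsor $L$ is trivial near the universal divisor. The pair $(Y_m,z_m)$ is then pulled back from the untwisted pair over $C^{(m)}$. In particular, its formation commutes with Gysin pullback along maps $\Sigma'\to\Sigma$ of smooth bases.

**Lemma 4.2.** *Let $k'/k$ be finite. Let $b\in N_m(k')$ have divisors $D_i=\sum_xa_i(x)\,x$, with $x$ running over a finite subset of $C(k')$. Choose coordinates and trivializations of $L$ to identify $(\mathrm{Gr}_m)_b$ with a product of copies of $\mathrm{Gr}$. Then, in its Chow group,*
$$b^!z_m=\bigotimes_x\ \prod_{i=1}^r v_i^{a_i(x)}.$$

*Proof.* Extend scalars to $k'$ and lift $b$ to $\tilde b\in\Sigma\times C^n$. Then $b^!z_m=\tilde b^!\pi^*z_m$. Since $\pi$ is flat, $\pi^*z_m$ is the closure of the product cycle over the locus of distinct points.

Near $\tilde b$, the Grassmannian factorizes according to the points $x$. An étale coordinate at $x$ identifies the corresponding factor with the pullback of the Grassmannian for $\mathbb A^1$. By multilinearity, it remains to prove the following.

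> Let $X_1,\dots,X_n$ be Schubert varieties. Let $Y\to\mathbb A^n$ be the closure of the family $X_1\times\dots\times X_n$ over distinct points of $\mathbb A^1$. Then $0^![Y]=[X_1]\cdots[X_n]$ in $CH_*(\mathrm{Gr})$.

This is the familiar agreement of the fusion and Pontryagin products. In characteristic zero everything is defined over $\mathbb Q$, so we may work over $\mathbb C$. Let $Y_\Delta$ be the part of $Y$ over the open unit polydisc. The universal bundle on $\mathbb C\times Y_\Delta$ is trivialized outside the open unit disc, so it gives a map
$$Y_\Delta\to\Omega^2BG(\mathbb C).$$
On the central fibre this is the restriction of the equivalence above. On a fibre over distinct points it is homotopic to the product of $n$ such maps, by the definition of multiplication in a double loop space. Since $Y_\Delta$ is proper over a connected manifold, its Gysin fibres at any two points are homologous in $Y_\Delta$. The assertion follows.

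In characteristic $p$, form the closure over $\mathbb Z_{(p)}$. Schubert cycles specialize to Schubert cycles, as one sees from their Demazure resolutions. Hence the special fibre of this closure is $[Y_{\mathbb F_p}]$ plus components lying over hyperplanes $x_i=x_j$.

The operation $0^!$ is successive intersection with the principal divisors of any linear coordinate system. Taking $x_i-x_j$ as the first coordinate shows that it kills the extra components. It also commutes with intersection with the divisor $p=0$ [Fu, §§2.4, 20.1–20.3]. So the identity in characteristic zero specializes to the identity in characteristic $p$. ∎

## 5. The Bott map is an isomorphism

The cycles $z_m$, formula (1) and Proposition 3.1 define
$$\beta:\ M(\Sigma)\otimes\mathcal Z_G=\bigoplus_mM(N_m)\{m\cdot e\}\longrightarrow\bigoplus_mM(Y_m)\longrightarrow M(\mathrm{Gr}^{\rm rat})\simeq M(\mathrm{Bun}_{\mathcal G}).$$
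By §4, $\beta$ is compatible, in the homotopy category, with maps $\Sigma'\to\Sigma$.

**Theorem 5.1.** *The map $\beta$ is an isomorphism.*

We use the following form of graded Nakayama.

**Lemma 5.2.** *Let $S$ be smooth and connected, and let $I_n,J_n$ $(n\ge0)$ be finite étale $S$-schemes. Let $s:\operatorname{Spec}k'\to S$, with $k'/k$ finite, split all of them. A morphism*
$$\phi:\bigoplus_nM_S(I_n)\{n\}\to\bigoplus_nM_S(J_n)\{n\}$$
*is invertible if $\operatorname{Hom}(\Lambda\{n\},s^!\phi)$ is bijective for every $n$.*

*Proof.* For finite étale $S$-schemes $I$ and $J$, duality gives
$$\operatorname{Hom}(M_S(I)\{n\},M_S(J)\{n'\}[j])=H^{2(n'-n)+j}(I\times_SJ,\Lambda(n'-n)).\tag{2}$$
This vanishes for $n'<n$. For $j=0$ it is $CH^{n'-n}(I\times_SJ)$, which also vanishes for $n'-n>\dim S$. The summands are compact, so $\phi$ is a triangular matrix.

Its diagonal entries lie in $CH^0(I_n\times_SJ_n)$. This is the group of $\pi_1(S)$-equivariant maps $\Lambda[I_{n,s}]\to\Lambda[J_{n,s}]$, compatibly with composition. The hypothesis says that the diagonal entries are bijective maps, so the diagonal part $\phi_0$ is invertible. Finally $\phi_0^{-1}\phi=1+\nu$, where $\nu$ strictly raises $n$. By (2), $\nu^{\dim S+1}=0$. ∎

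*Proof of Theorem 5.1.*

**Step 1: fix the support.** Say that $(D_1,\dots,D_r)\in N_m(S)$ is supported on $D$ if every $|D_i|$ lies in $|D|$. For $(S,D)\in\mathcal R$ there is a natural map $(N_m)_D\times_{N_m}Y_m\to\mathrm{Gr}_D$. So (1) gives
$$\beta_D:\bigoplus_mM((N_m)_D)\{m\cdot e\}\to M(\mathrm{Gr}_D),$$
naturally in $(S,D)$. By Lemma 2.2, $\beta=\operatorname{colim}_{\mathcal R}\beta_D$. It suffices to prove that each $\beta_D$ is invertible.

Let $Q_m\subset S\times C^{(m)}$ be the reduced locus where all $|D_i|$ lie in $|D|$. It is closed, because the universal divisors are flat and hence open over the base. It is finite over $S$. The presheaf $(N_m)_D$ is the union of the nilpotent thickenings of $Q_m$, so we may replace it by $Q_m$. Thus $\beta_D$ is the $!$-pushforward of a map in $DM(S)$,
$$\phi_{S,D}:\bigoplus_mM_S(Q_m)\{m\cdot e\}\to M_S(\mathrm{Gr}_D),$$
obtained from the $!$-pullbacks of the $z_m$ to the $Q_m$. Everything here is proper or ind-proper over $S$. Hence $h^!\phi_{S,D}=\phi_{S',h^*D}$ for every $h:S'\to S$.

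**Step 2: stratify.** We prove that $\phi_{S,D}$ is invertible. By Noetherian induction and the triangle $i_*i^!\to\mathrm{id}\to j_*j^*$, it suffices to do so over some nonempty open subset of $S$. We may also pull back along a finite universal homeomorphism. We can therefore assume that:

* $S$ is smooth, affine and connected;
* $|D|$ is the support of a divisor $E$ that is finite étale over $S$;
* the formal neighbourhood of $E$ has a coordinate, and $L$ is trivial on it.

For the second condition, make a finite purely inseparable extension of the function field so that the reduced generic fibre of $D$ is étale, and spread out. Under these assumptions, $\mathrm{Gr}_D$ is the Weil restriction of $\mathrm{Gr}\times E$ along $E\to S$.

**Step 3: the source.** Let $I_n$ be the finite étale $S$-scheme whose geometric fibre consists of the functions $a:E_s\to\mathbb N^r$ with $\sum_xa(x)\cdot e=n$. There are finitely many such functions because every $e_i\ge1$. The map
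$$I_n\to\coprod_{m\cdot e=n}Q_m,\qquad a\mapsto\Big(\sum_xa_i(x)\,x\Big)_i,$$
is finite and bijective on geometric points. So it is a universal homeomorphism, and the source of $\phi_{S,D}$ is $\bigoplus_nM_S(I_n)\{n\}$.

**Step 4: the target.** Let $J_n$ be the finite étale $S$-scheme parametrizing assignments of a Schubert cell to each point of $E_s$, with total dimension $n$. The products of cells of total dimension at most $n$ form a closed subscheme of $\mathrm{Gr}_D$, projective over $S$.

A Weil restriction of affine space along $E\to S$ is a vector bundle. So the $n$-th stratum of this filtration is a vector bundle of rank $n$ over $J_n$. By localization, $M_S(\mathrm{Gr}_D)$ has an exhaustive increasing filtration with quotients $M_S(J_n)\{n\}$. The connecting maps lower the twist, and therefore vanish by (2). Hence
$$M_S(\mathrm{Gr}_D)\simeq\bigoplus_nM_S(J_n)\{n\}.$$

**Step 5: apply Bott's theorem.** Choose $s:\operatorname{Spec}k'\to S$ splitting $E$, with $k'/k$ finite. It splits every $I_n$ and $J_n$. By Lemma 4.2 and naturality of (1), the map $\operatorname{Hom}(\Lambda\{n\},s^!\phi_{S,D})$ is
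$$\Lambda[I_{n,s}]\to CH_n\Big(\prod_{x\in E_s}\mathrm{Gr}\Big),\qquad a\mapsto\bigotimes_{x\in E_s}\prod_iv_i^{a_i(x)}.$$
By Theorem 4.1 it carries a basis to a basis. Lemma 5.2 shows that $\phi_{S,D}$ is invertible. ∎

Taking $\Sigma=\operatorname{Spec}k$ and $L$ trivial proves Theorem A(1).

## 6. Proofs of the remaining statements

### 6.1. Theorem A(2) and Corollary B

Fix a nonzero effective divisor $D_0$ on $C$. Following [BGL], let $\mathrm{Div}_{n,d}(j)$ be the smooth projective Quot scheme of subsheaves of $\mathcal O(jD_0)^n$ of rank $n$ and degree $d$. We claim that
$$\operatorname{colim}_j\mathrm{Div}_{n,d}(j)\to\mathrm{Bun}_{n,d}\tag{3}$$
is a universal equivalence.

Over a family $\mathcal E$ on $C_S$, and for large $j$, the fibre is the locus of fibrewise injective maps in the vector bundle with fibres $\operatorname{Hom}(\mathcal E_s,\mathcal O(jD_0)^n)$. For fixed $c$ and large $j$, evaluation at $c$ distinct points is surjective in every geometric fibre. A noninjective map has zero determinant at all these points, so such maps have codimension at least $c$. Lemma 2.1(b) proves the claim.

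By [HP1, Theorem 1.1], the motive of $\mathrm{Bun}_{n,d}$ defined there is $\operatorname{hocolim}M(\mathrm{Div}_{n,d}(j))$. It therefore agrees with ours.

Now let $G'$ and $A$ be as in Theorem A. A split maximal torus of $G'$ surjects onto $A$ with kernel the split torus $T$. This surjection splits, so $G'=G\rtimes A$, with $A$ acting through $T_{\rm ad}$.

The stack $\mathrm{Bun}_A^\theta$ is a product of stacks $\mathrm{Bun}_{1,d}$. So (3) gives smooth projective schemes $\Sigma_j$ and a universal equivalence $\operatorname{colim}\Sigma_j\to\mathrm{Bun}_A^\theta$. Let $\mathcal G_j$ be the twist of $G$ by the resulting $A$-torsor on $C_{\Sigma_j}$. Then
$$\Sigma_j\times_{\mathrm{Bun}_A}\mathrm{Bun}_{G'}=\mathrm{Bun}_{\mathcal G_j}.$$
The isomorphisms of Theorem 5.1 commute with the transition maps, so
$$M(\mathrm{Bun}^\theta_{G'})\simeq\operatorname{hocolim}_jM(\mathrm{Bun}_{\mathcal G_j})\simeq\operatorname{hocolim}_jM(\Sigma_j)\otimes\mathcal Z_G\simeq M(\mathrm{Bun}_A^\theta)\otimes\mathcal Z_G .$$
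This proves Theorem A(2).

For Corollary B take $G'=GL_n$. The group $SL_n$ has exponents $1,\dots,n-1$ and no torsion primes. A rational point of $C$ gives $\mathrm{Bun}_{1,d}\simeq\operatorname{Jac}C\times B\mathbb G_m$. ∎

### 6.2. Theorem C

Here $\Lambda=\mathbb Q$, so $M$ satisfies h-descent, and in particular fppf descent [CD2, §14.3]. Write $\bar G=G/\mu$. Choose $x\in C(k)$ and a cocharacter $\lambda$ of $T/\mu$ representing $\theta$. Let $\mathcal G$ be the twist of $G$ by $\mathcal O(\lambda x)$. The central extension by $\mu$ makes
$$q:\mathrm{Bun}_{\mathcal G}\to\mathrm{Bun}^\theta_{\bar G}$$
an fppf torsor under $\mathrm{Bun}_\mu\simeq\Gamma\times B\mu$. Here $\Gamma$ is the finite group scheme of $\mu$-torsors on $C$ trivialized at $x$.

By Theorem 5.1 it suffices to show that $M(q)$ is invertible. This can be checked after a finite extension of $k$, so assume that all points of $\Gamma$ and $\mu$ are rational. Then $M(B\mu)=\mathbb Q$ and $M(\mathrm{Bun}_\mu)=\mathbb Q[\Gamma(k)]$. By descent, $M(q)$ is the projection to the $\Gamma(k)$-coinvariants. We show that the translation $\tau_\zeta$ by any $\zeta\in\Gamma(k)$ acts as the identity on $M(\mathrm{Bun}_{\mathcal G})$.

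Let $\Sigma=(\operatorname{Jac}C)^r$, with its universal $T$-torsor normalized at $x$. Since $T\subset\mathcal G$, this induces a $\mathcal G$-torsor on $C_\Sigma$. Its automorphism group $\mathcal G_1$ is again a twist of $G$ by a $T_{\rm ad}$-torsor, and twisting identifies $\mathrm{Bun}_{\mathcal G_1}$ with $\Sigma\times\mathrm{Bun}_{\mathcal G}$. The Bott map of $\mathcal G_1$, followed by projection, gives
$$\psi:M(\Sigma)\otimes\mathcal Z_G\to M(\mathrm{Bun}_{\mathcal G}).$$

At $0\in\Sigma$, the map $\psi$ restricts to the Bott map $\beta$ of $\mathcal G$. The torsor $\zeta$ induces a torsion point $\sigma\in\Sigma(k)$. Because $\mu$ is central, the $T_{\rm ad}$-torsor induced by $\zeta$ is canonically trivial. Thus $(\mathcal G_1)_\sigma=\mathcal G$, and the twisting identification at $\sigma$ is $\tau_\zeta$. Hence $\psi$ restricts at $\sigma$ to $\tau_\zeta\circ\beta$.

Multiplication by a nonzero integer on $\Sigma$ induces an automorphism of $CH_0(\Sigma)_{\mathbb Q}$ [Be]. So $[\sigma]=[0]$ in $CH_0(\Sigma)_{\mathbb Q}=\operatorname{Hom}(\mathbb Q,M(\Sigma))$. Therefore $\tau_\zeta\circ\beta=\beta$. Since $\beta$ is invertible, $\tau_\zeta$ acts as the identity. ∎

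### 6.3. Corollary D

Let $\mathcal X$ be $\mathrm{Bun}_G$, or a component of $\mathrm{Bun}_{\bar G}$ when $\Lambda=\mathbb Q$. It is exhausted by finite type opens whose complements have codimension tending to infinity [BD, §3]. Each such open is a quotient $[Y/GL_d]$, with $Y$ smooth, quasi-projective and linearized. By Lemma 2.1(b), the colimit of the smooth schemes
$$\big(Y\times\operatorname{Inj}(\mathbb A^d,\mathbb A^{d+j})\big)/GL_d\tag{4}$$
maps to $[Y/GL_d]$ by a universal equivalence. Here $\operatorname{Inj}$ denotes injective linear maps.

Fix $n$. Let $\mathcal N$ be the subcategory generated under colimits and extensions by the $M(X)\{c\}$, with $X$ smooth and $c\ge n$. By Gysin triangles, removing a closed subset of codimension at least $n$ from a smooth scheme gives a map of motives with cone in $\mathcal N$. Using (4), the same holds for the quotient stacks above and for vector bundles over them.

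Take a sufficiently large open of $\mathcal X$ and a sufficiently large $j$, and let $U$ be the scheme (4). Then:

* the cone of $M(U)\to M(\mathcal X)$ lies in $\mathcal N$;
* $[U]\mathbb L^{-\dim U}\equiv[\mathcal X]\mathbb L^{-\dim\mathcal X}$ modulo dimension $\le-n$.

The composite
$$M(U)\to M(\mathcal X)\simeq\mathcal Z_G\to\bigoplus_{m\cdot e<n}M(C^{(m)})\{m\cdot e\}$$
has a compact cone lying in $\mathcal N$. That cone therefore lies in the thick subcategory generated by the $M(X)\{c\}$ with $c\ge n$. Dualize, using $M(X)^\vee=M^c(X)\{-\dim X\}$. We obtain
$$[\mathcal X]\mathbb L^{-\dim\mathcal X}\equiv\sum_{m\cdot e<n}[C^{(m)}]\,\mathbb L^{-\sum_im_i(e_i+1)}$$
modulo dimension $\le-n$. Since $\dim\mathcal X=(g-1)\dim G$, letting $n\to\infty$ proves the formula. For $\bar G$, sum over the components. ∎

### 6.4. The torsion primes must be inverted

Let $k=\mathbb C$. Suppose Theorem A(1) holds over a ring in which a torsion prime $\ell$ is not invertible. Then it holds over a field $\mathbb F$ of characteristic $\ell$.

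The approximation in §6.3 also works over $\mathbb Z$. It shows that the integral Betti realization of $M(\mathrm{Bun}_G)$ has finitely generated homology in each degree. Constant bundles and evaluation at a point make $BG$ a retract of $\mathrm{Bun}_G$. The homology of $BG(\mathbb C)$ has $\ell$-torsion [Bor]. Hence some $\mathbb F$-Betti number of $\mathrm{Bun}_G$ exceeds the corresponding rational Betti number.

On the other hand, symmetric powers of $C$ have torsion-free homology [Ma]. The formula over $\mathbb F$, together with Theorem A(1) over $\mathbb Q$, makes these Betti numbers equal. This contradiction completes the proof of Theorem A. ∎
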